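\documentclass[parskip=half,bibliography=totoc]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Ric}{\mathrm{Ric}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prob}[thm]{Problem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
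\newtheorem{mydef}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{Einstein manifolds of cohomogeneity one with nilpotent symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the complete Einstein manifolds, of any dimension, on which a simply connected nilpotent Lie group acts properly and isometrically with orbits of codimension one. Those which are not flat are determined by a filtration of the Lie algebra together with a nilsoliton metric on the associated graded algebra, and all such data occur. In particular, every left-invariant metric on a nilpotent group is the conformal infinity of exactly one complete invariant Einstein metric. The classification extends to unimodular completely solvable groups. For the Heisenberg groups we list the isometry classes. In dimension four there are two, and no rotational symmetry needs to be assumed.
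\end{abstract}

\tableofcontents

\section{Introduction}

Cort\'es and Saha \cite{CS} proved that, up to homothety, $\R^4$ carries just two complete Einstein metrics invariant under $\mathrm{SO}(2)\ltimes\mathrm{Heis}_3$: the complex hyperbolic metric and the one-loop deformed universal hypermultiplet. Cort\'es and Murcia \cite{CM} replaced the rotational symmetry by the hypothesis of self-duality. In higher dimensions, Thompson \cite{T} constructed one inhomogeneous complete Einstein metric on $\R\times G$ for each non-flat unimodular solvsoliton $G$, from an ansatz in which all orbits are homothetic to the soliton. Recently Li and Liu \cite{LL} obtained infinite families of conformally K\"ahler Poincar\'e--Einstein four-manifolds with circle symmetry and a nilmanifold cusp.

In this paper we find all complete $G$-invariant Einstein metrics
\[ g=dt^2+g_t \quad\text{on}\quad \R\times G, \]
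where $G$ is any simply connected unimodular solvable Lie group of dimension $n\ge2$ with positive semi-definite Killing form. This covers all nilpotent and all unimodular completely solvable groups. We make no ansatz for the left-invariant metrics $g_t$, and $G$ need not admit a soliton.

Apart from flat space, the Einstein constant is negative, and we normalize it to $-n$. The mean curvature of the orbits then never vanishes (Proposition \ref{bounds:prop}), so one end contracts and the other expands. At the expanding end the growth rates of the lengths $|X|_{g_t}$ define a filtration of the Lie algebra $\g$. The leading coefficients define a scalar product on the associated graded algebra, whose extension by the grading derivation is an Einstein solvmanifold (Proposition \ref{asym:prop}). We call such algebraic data a \emph{structure at infinity}.

Our main result is that every structure at infinity comes from exactly one complete Einstein metric (Theorem \ref{main:thm}). For the trivial filtration this says that every left-invariant metric on $G$ is the conformal infinity of a unique complete invariant Einstein metric (Corollary \ref{PE:cor}). For $G=\mathrm{Heis}_{2m+1}$ the isometry classes consist of complex hyperbolic space and of $m$ families of inhomogeneous metrics, with $0,1,\dots,m-1$ parameters (Corollary \ref{heis:cor}). The case $m=1$ is the main theorem of \cite{CS} without the assumption of $\mathrm{SO}(2)$-symmetry.

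Several ingredients are borrowed. The description of the Ricci curvature as a moment map, and the convexity that goes with it, are standard for solvmanifolds \cite{He,La}. B\"ohm and Lafuente \cite{BL} combined such estimates with the maximum principle on compact orbit spaces. The Lorentzian metric on the space of metrics is due to DeWitt \cite{D}, and geodesic homotopies are a familiar tool for harmonic maps \cite{Ha}. Filtered conformal infinities modelled on symmetric spaces appear in \cite{Bi,BM}. What makes the classification possible is that completeness confines the curve $g_t$ to a region where it is a timelike geodesic, and that on this region the length functional is concave.

\section{Riemannian metrics with nilpotent or solvable symmetry}

This section introduces the groups and metrics to be considered. The letter $C$ denotes positive constants which may change from line to line.

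\subsection{The groups}

Fix $n\ge 2$. Let $\cC\subset\Lambda^2(\R^n)^*\otimes\R^n$ be the set of unimodular solvable Lie brackets $\mu$ whose Killing form $B_\mu$ is positive semi-definite. It is a closed cone, invariant under the action $Y\cdot\mu=Y\mu(Y^{-1}\cdot,Y^{-1}\cdot)$ of $\mathrm{GL}(n,\R)$. The derivative of this action is
\[ \pi(A)\mu=A\mu(\cdot,\cdot)-\mu(A\cdot,\cdot)-\mu(\cdot,A\cdot). \]
We put $|\mu|^2=\sum_{i,j,k}(\mu_{ij}^k)^2$. For symmetric matrices we put $\la A,A'\ra=\tr AA'$, and $A^\circ$ is the trace-free part of $A$.

Throughout, $G$ is a simply connected Lie group whose Lie algebra $\g$ is isomorphic to an element of $\cC$. The left-invariant metrics on $G$ form the symmetric space $\cP\cong\mathrm{GL}(n,\R)/\mathrm{O}(n)$, which is a Hadamard manifold. A \emph{frame} at a point of $\cP$ is a linear isometry $Y:\g\to\R^n$. It carries the bracket of $\g$ to some $\mu\in\cC$. It also identifies tangent vectors of $\cP$ with symmetric matrices, $A$ being the velocity of the geodesic $s\mapsto\la e^{sA}Y\cdot,e^{sA}Y\cdot\ra$.

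Let $u:\cP\to\R$ be the logarithm of the volume density with respect to a fixed Haar measure. Its gradient is the parallel field $I$. We write points of $\cP$ as pairs $(u,\gamma)$, where $\gamma$ lies in the space $\cP_1$ of scalar products modulo scaling. The level sets of $u$ are totally geodesic copies of the Hadamard manifold $\cP_1$.

\subsection{Principal actions of cohomogeneity one}

Let $G$ act properly and isometrically on a complete connected manifold $M$ of dimension $n+1$. The action is free, since $G$ has no non-trivial compact subgroup. A unit speed normal geodesic gives an equivariant covering $\R\times G\to M$, under which the metric becomes
\begin{equation}\label{metric:eq}
g=dt^2+g_t,\qquad g_t\in\cP,\quad t\in\R.
\end{equation}
Conversely, every metric (\ref{metric:eq}) is complete. The covering is a diffeomorphism unless $M/G$ is a circle. In that case $u(g_t)$ is periodic because $G$ is unimodular, and Proposition \ref{bounds:prop} will exclude this for non-flat Einstein metrics. So we are led to the following question.

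\begin{prob}
For which curves $(g_t)_{t\in\R}$ in $\cP$ is the metric (\ref{metric:eq}) Einstein?
\end{prob}

Along a curve $g_t$ we always use frames $Y(t)$ for which $L=Y'Y^{-1}$ is symmetric. They are parallel, so the curve has velocity $L$ and covariant acceleration $L'$. The matrix $L$ is the shape operator of the orbits, $H=\tr L=u'$ is their mean curvature, and the bracket in the frame $Y(t)$ satisfies $\mu'=\pi(L)\mu$.

\section{Einstein equation for invariant metrics}

We first collect what is needed about the curvature of the orbits. We then state the Einstein equation and put it in variational form.

\subsection{Ricci curvature of the orbits}

For $\mu\in\cC$ let $\Ric=\Ric_\mu$ be the Ricci endomorphism of the standard scalar product, and let $S(\mu)$ be \emph{minus} its scalar curvature. For unimodular brackets one has
\begin{equation}\label{ric:eq}
S(\mu)=\tfrac14|\mu|^2+\tfrac12\tr B_\mu,\qquad
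\tr(\Ric\,A)=\tfrac14\la\pi(A)\mu,\mu\ra-\tfrac12\tr(B_\mu A)
\end{equation}
for all matrices $A$, see \cite{La}. In particular $S$ bounds $|\mu|^2/4$ on $\cC$. The derivative of $S(e^{sA}\cdot\mu)$ at $s=0$ is $2\tr(\Ric\,A)$, so $\tr(\Ric\,A)=0$ for every derivation $A$. For symmetric $A$ the second derivative is
\begin{equation}\label{q:eq}
q_\mu(A)=|\pi(A)\mu|^2+2\tr(B_\mu A^2)\ge0 .
\end{equation}
Thus $S$ is a convex function on $\cP$, with gradient $2\Ric$ and Hessian $q$.

\begin{prop}\label{pinch:prop}
\begin{enumerate}[(i)]
\item For every $\mu\in\cC$ there is a symmetric matrix $A$ with $\tr A>|A|$ such that $s\mapsto S(e^{sA}\cdot\mu)$ is non-decreasing.
\item There is a constant $b>\frac1{n-1}$ such that $|\Ric|^2\ge bS^2$ on $\cC$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) The nilradical $\n$ contains the derived algebra. If $\dim\n\le1$, then unimodularity makes $\n$ central, so the algebra is nilpotent and equal to $\n$, contrary to $n\ge2$. Hence $\dim\n\ge2$. Put $\n^0=\R^n$, $\n^1=\n$ and $\n^{j+1}=\mu(\n,\n^j)$ for $j\ge1$. Let $A$ be multiplication by $j$ on the orthogonal complement of $\n^{j+1}$ in $\n^j$. Then $A\ge0$ has rank at least two, so $\tr A>|A|$. Since $\mu(\n^i,\n^j)\subset\n^{i+j}$, the norm $|e^{sA}\cdot\mu|$ is non-decreasing. Since $\n\subset\ker B_\mu$, the term $\tr(B_\mu e^{-2sA})$ is constant.

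(ii) Let $\mu\ne0$ and let $A$ be as in (i). Then $0\le\la\Ric,A\ra=\la\Ric^\circ,A^\circ\ra-\frac Sn\tr A$, and $|A^\circ|^2<\frac{n-1}n(\tr A)^2$. This gives $|\Ric^\circ|^2>\frac{S^2}{n(n-1)}$, that is, $|\Ric|^2>\frac{S^2}{n-1}$. The claim follows because $\cC\cap\{S=1\}$ is compact.
\end{proof}

We put $S_*=n/b$. The strict inequality $S_*<n(n-1)$ will be essential. We fix a number $S_1$ with $S_*<S_1<n(n-1)$ and write
\[ P=n(n-1)-S,\qquad P_1=n(n-1)-S_1>0 . \]

\subsection{Einstein equation}

\begin{prop}
The metric (\ref{metric:eq}) is Einstein with constant $\Lambda$ if and only if
\begin{align}
L'+HL&=\Ric-\Lambda I,\label{E1}\\
H'+|L|^2&=-\Lambda,\label{E2}\\
\tr(L\ad_\mu X)&=0\quad\text{for all }X\in\R^n.\label{E3}
\end{align}
Suppose that (\ref{E1}) holds with $\Lambda=-n$, and put $\chi=H^2-|L|^2-P$. Then $e^{2u}\chi$ is constant, and (\ref{E2}) is equivalent to
\begin{equation}\label{con:eq}
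H^2-|L|^2=P .
\end{equation}
\end{prop}

\begin{proof}
The three equations are the tangential, normal and mixed parts of the Einstein equation for a family of equidistant hypersurfaces \cite{EW}. In the mixed part we have used that $(\operatorname{div}L)(X)=\tr(L\ad X)$ on a unimodular group. For $\Lambda=-n$ the trace of (\ref{E1}) is $H'=n^2-S-H^2$, whence $H'+|L|^2-n=-\chi$. Together with (\ref{E1}) and $S'=2\la\Ric,L\ra$ it also gives $\chi'=-2H\chi$.
\end{proof}

Unless stated otherwise, $\Lambda=-n$ from now on.

\subsection{Variational form}

A curve in $\cP$ with $H>0$ can be written as a graph $u\mapsto(u,\gamma(u))$. We denote $d/du$ by a dot and put
\[ c=\sqrt{(n-1)/n},\qquad Q=c^2-|\dot\gamma|^2 . \]
Then $\dot\gamma=L^\circ/H$ and $H^2Q=H^2-|L|^2$.

\begin{mydef}
A smooth curve $\gamma$ in $\cP_1$ is \emph{admissible} if $Q>0$ and $S\le S_1$ along its graph. For such a curve we put
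\[ H_\gamma=\sqrt{P/Q},\qquad p=H_\gamma\dot\gamma,\qquad \cE(\gamma)=\nabla_up+p-\Ric^\circ/H_\gamma . \]
\end{mydef}

Note that $c^2H_\gamma^2=|p|^2+P$. In particular $H_\gamma\ge\sqrt{P_1}$. For a variation $\gamma_s$ with $\xi=\partial_s\gamma_s$ we have
\begin{equation}\label{var:eq}
-\partial_s\big(e^u\sqrt{PQ}\big)=e^u\big(\la p,\nabla_u\xi\ra+\la\Ric^\circ,\xi\ra/H_\gamma\big)
=\partial_u\big(e^u\la p,\xi\ra\big)-e^u\la\cE(\gamma),\xi\ra .
\end{equation}

\begin{prop}\label{red:prop}
Up to translation in $t$, the solutions of (\ref{E1}) and (\ref{E2}) with $H>0$ and $S\le S_1$ correspond, via $dt=du/H_\gamma$, to the admissible curves with $\cE(\gamma)=0$.
\end{prop}

\begin{proof}
Equation (\ref{con:eq}) says that $H=H_\gamma$. Given this, $p=L^\circ$, and $\cE(\gamma)=0$ is the trace-free part of (\ref{E1}). It remains to recover the trace. If $L'+HL-\Ric-nI=\theta I$, then $\chi'=-2H\chi+2(n-1)H\theta$. So $\chi=0$ forces $\theta=0$.
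\end{proof}

The next inequality expresses the concavity of $\int e^u\sqrt{PQ}\,du$. We shall use it for both uniqueness and existence.

\begin{prop}\label{conv:prop}
Let $\gamma_0,\gamma_1$ be admissible and let $d(u)=\dist(\gamma_0(u),\gamma_1(u))$. Let $s\mapsto\gamma_s(u)$, $s\in[0,1]$, be the geodesic joining the two points, with velocity $\xi_s$, and put $w=\la p_1,\xi_1\ra-\la p_0,\xi_0\ra$. Then, almost everywhere,
\begin{equation}\label{conv:eq}
\partial_u(e^uw)\ge\sqrt{P_1}\,e^u\dot d^{\,2}-e^ud\,\big(|\cE(\gamma_0)|+|\cE(\gamma_1)|\big).
\end{equation}
\end{prop}

\begin{proof}
Convexity of $S$ gives $\partial_s^2P\le0$. For fixed $u$, the field $\dot\gamma_s$ is a Jacobi field in non-positive curvature, and $|\xi_s|=d$. Hence
\[ \partial_s^2Q\le-2|\nabla_s\dot\gamma_s|^2=-2|\nabla_u\xi_s|^2\le-2\dot d^{\,2}. \]
In particular $P$ and $Q$ are concave in $s$, so every $\gamma_s$ is admissible. Moreover,
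\[
\partial_s^2\sqrt{PQ}=\frac{Q\,\partial_s^2P+P\,\partial_s^2Q}{2\sqrt{PQ}}-\frac{(Q\,\partial_sP-P\,\partial_sQ)^2}{4(PQ)^{3/2}}
\le-\sqrt{P/Q}\;\dot d^{\,2}\le-\sqrt{P_1}\,\dot d^{\,2}.
\]
Now integrate over $s\in[0,1]$ and use (\ref{var:eq}) at $s=0$ and $s=1$.
\end{proof}

\section{Solutions}

\subsection{Stationary solutions and structures at infinity}

A \emph{stationary pair} $(\nu,D)$ consists of $\nu\in\cC$ and a symmetric derivation $D$ of $\nu$ such that
\begin{equation}\label{stat:eq}
\Ric_\nu=(\tr D)D-nI,\qquad \tr D>0 .
\end{equation}
Since $D$ is a derivation, $\la\Ric_\nu,D\ra=0$ and $q_\nu(D)=0$. Pairing (\ref{stat:eq}) with $D$, with $I$ and with $\Ric_\nu$ gives
\begin{equation}\label{statid:eq}
|D|^2=n,\qquad S(\nu)=n^2-(\tr D)^2,\qquad |\Ric_\nu|^2=nS(\nu).
\end{equation}
The last identity implies $S(\nu)\le S_*$. Pairing with $\ad_\nu X$ gives $\tr(D\ad_\nu X)=0$. So the stationary pairs are precisely the solutions of (\ref{E1})--(\ref{E3}) with $H>0$ and $(\mu,L)$ constant. They are the familiar Einstein solvmanifolds $\R\ltimes_DG_\nu$, obtained by extending a solvsoliton or an abelian group \cite{He,La}.

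By a \emph{filtration} of $\g$ we mean an increasing, right-continuous family of subspaces $(F_a)_{a\in\R}$, equal to $0$ for $a\ll0$ and to $\g$ for $a\gg0$, such that $[F_a,F_{a'}]\subset F_{a+a'}$. The associated graded Lie algebra $\gr\g=\bigoplus_aF_a/F_{<a}$ has the \emph{grading derivation} $D$, which is multiplication by $a$ on $F_a/F_{<a}$.

\begin{mydef}
A \emph{structure at infinity} on $\g$ is a filtration together with Euclidean norms $\|\cdot\|_a$ on the spaces $F_a/F_{<a}$, such that the orthogonal sum $\gr\g$ and its grading derivation satisfy (\ref{stat:eq}).
\end{mydef}

For example, every scalar product on $\g$ is a structure at infinity for the \emph{trivial filtration} $F_{<1}=0$, $F_1=\g$. Here $\gr\g$ is abelian and $D=I$.

Given a structure at infinity, choose a splitting of the filtration and orthonormal bases of the summands. This identifies $\g$ and $\gr\g$ with $\R^n$, and $D$ with a matrix $\mathrm{diag}(d_1,\dots,d_n)$. We call the geodesic
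\[ \hat g_t=\la e^{tD}\cdot,e^{tD}\cdot\ra \]
a \emph{model ray}. In the frame $e^{tD}$ the bracket $\hat\mu(t)$ has components $e^{t(d_k-d_i-d_j)}\hat\mu(0)_{ij}^k$. The condition $[F_a,F_{a'}]\subset F_{a+a'}$ says exactly that $\hat\mu(t)$ converges as $t\to\infty$. The convergence is then exponential, and the limit is the bracket $\nu$ of $\gr\g$. Thus $\nu\in\cC$ and $(\nu,D)$ is a stationary pair.

Two splittings differ by a matrix $U$ such that $U-I$ strictly lowers the filtration. Then $e^{tD}Ue^{-tD}\to I$ exponentially, so the distance between the two model rays decays exponentially. Finally, any curve $g_t$ with $\dist(g_t,\hat g_t)\to0$ determines the structure at infinity by
\begin{equation}\label{rec:eq}
F_a=\{X\in\g: |X|_{g_t}=O(e^{at})\text{ as }t\to\infty\},\qquad
\|X+F_{<a}\|_a=\lim_{t\to\infty}e^{-at}|X|_{g_t}.
\end{equation}

\subsection{Bounds for complete solutions}

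\begin{prop}\label{bounds:prop}
Let the complete metric (\ref{metric:eq}) be Einstein with constant $\Lambda$. If $\Lambda\ge0$, then $G$ is abelian and $g$ is flat. If $\Lambda=-n$, then
\[ S\le S_*,\qquad P_1\le H^2-|L|^2,\qquad |H|\le n . \]
In particular $H$ never vanishes and $(\mu,L)$ is bounded.
\end{prop}

\begin{proof}
By (\ref{E2}) we have $H'\le-\Lambda-H^2/n$ on all of $\R$. If $\Lambda\ge0$, this forces $H=0$, since otherwise $H$ blows up in finite time in one direction. Then $\Lambda=0$ and $L=0$, so $\Ric=0$ by (\ref{E1}) and $\mu=0$ by (\ref{ric:eq}).

If $\Lambda=-n$, the same argument gives $|H|\le n$. By (\ref{E1}) and Proposition \ref{pinch:prop},
\[ S''+HS'=q_\mu(L)+2|\Ric|^2-2nS\ge2bS(S-S_*). \]
We may assume $S>0$. For $t_0\in\R$ and $R\ge1$ let $\eta=(1-(t-t_0)^2/R^2)^2$ on $[t_0-R,t_0+R]$. At a maximum point of $\eta S$ we have $\eta S'=-\eta'S$ and $(\eta S)''\le0$. Hence, at that point,
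\[ 2b\,\eta(S-S_*)\le2(\eta')^2/\eta-\eta''+n|\eta'|\le C/R . \]
Thus $S(t_0)\le S_*+C/R$, and we let $R\to\infty$. The remaining inequality follows from (\ref{con:eq}).
\end{proof}

Replacing $t$ by $-t$ if necessary, we can arrange that $H>0$.

\begin{mydef}
A \emph{complete solution} is a metric (\ref{metric:eq}) on $\R\times G$ which is Einstein with constant $-n$ and has $H>0$.
\end{mydef}

\subsection{Asymptotics of complete solutions}

We need a standard fact about ordinary differential equations.

\begin{lem}\label{ode:lem}
Let $\kappa>0$ and let $\mathbb A$ be a matrix having no eigenvalue with real part in $\left]-\kappa,0\right[$. Let $f(t,y)$ be smooth, and suppose that for some $\varepsilon>0$, for large $t$ and for small $y$,
\[ |f(t,0)|\le Ce^{-\varepsilon t},\qquad|\partial_yf(t,y)|\le C(e^{-\varepsilon t}+|y|). \]
Then $y'=\mathbb Ay+f(t,y)$ has an exponentially decaying solution on some half-line $\left[T,\infty\right[$. Any two exponentially decaying solutions differ by $O(e^{-at})$ for every $a<\kappa$.
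\end{lem}

\begin{proof}
Let $\Pi_-$ and $\Pi_+$ be the spectral projections for the real parts $\le-\kappa$ and $\ge0$. For $0<a<\kappa$ let $\mathcal X_a$ be the space of continuous functions on $\left[T,\infty\right[$ with finite norm $\sup e^{at}|y(t)|$. The operator
\[ \mathcal Gv(t)=\int_T^te^{(t-s)\mathbb A}\Pi_-v(s)\,ds-\int_t^\infty e^{(t-s)\mathbb A}\Pi_+v(s)\,ds \]
is a right inverse of $d/dt-\mathbb A$ and is bounded on $\mathcal X_a$, uniformly in $T$. For $a<\varepsilon$ and large $T$, the map $y\mapsto\mathcal Gf(\cdot,y)$ is a contraction of the unit ball of $\mathcal X_a$. This proves existence.

The difference $z$ of two exponentially decaying solutions satisfies $z'=\mathbb Az+V(t)z$ with $V=O(e^{-\delta t})$ for some $\delta>0$. The function $z-\mathcal G(Vz)$ is a decaying solution of $y'=\mathbb Ay$, so it lies in every $\mathcal X_a$. Hence $z\in\mathcal X_a$ implies $z\in\mathcal X_{a'}$ for all $a'<\min(a+\delta,\kappa)$, and we iterate.
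\end{proof}

\begin{prop}\label{asym:prop}
Let $g$ be a complete solution.
\begin{enumerate}[(i)]
\item All accumulation points of $(\mu,L)$ as $t\to\pm\infty$ are stationary pairs. The limits $H_\pm=\lim_{t\to\pm\infty}H$ exist, and $H_-<H_+$ unless $g$ is stationary.
\item There is a structure at infinity whose model rays satisfy $\dist(g_t,\hat g_t)=O(e^{-\delta t})$ as $t\to\infty$, for some $\delta>0$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Consider the bounded function
\[ \Phi=H(3n-|L|^2)+2\la\Ric,L\ra . \]
The last term is $S'$, and $S''=q_\mu(L)+2\la\Ric,L'\ra$. Using $|L|^2=n-H'$ and $\Ric-HL=L'-nI$ we find
\begin{equation}\label{lyap:eq}
\Phi'=H'(2n+H')+2\la\Ric-HL,L'\ra+q_\mu(L)=(H')^2+2|L'|^2+q_\mu(L).
\end{equation}
In particular $\Phi'\ge|L'|^2+|\mu'|^2$, and $\Phi$ has limits $\Phi_\pm$ as $t\to\pm\infty$. The two limit sets of the bounded trajectory $(\mu,L)$ are compact and invariant, and $\Phi$ is constant on each. So they consist of stationary pairs. At a stationary pair $\Phi=2n\tr D$. Hence $H\to\Phi_\pm/2n$, and (i) follows.

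(ii) We first show that, for large $t$,
\begin{equation}\label{loj:eq}
\Phi_+-\Phi\le C\,\Phi' .
\end{equation}
By compactness it suffices to prove this when $(\mu,L)$ is close to a given point $(\nu,D)$ of the forward limit set. Let $l_1\le\dots\le l_n$ and $d_1\le\dots\le d_n$ be the eigenvalues of $L$ and $D$. Work in an orthonormal eigenbasis of $L$ and put $\tilde D=\mathrm{diag}(d_i)$. By (\ref{ric:eq}) and (\ref{q:eq}),
\begin{align*}
2\la\Ric,\tilde D\ra&=\tfrac12\sum(d_k-d_i-d_j)(\mu_{ij}^k)^2-\sum d_i(B_\mu)_{ii},\\
q_\mu(L)&=\sum(l_k-l_i-l_j)^2(\mu_{ij}^k)^2+2\sum l_i^2(B_\mu)_{ii}.
\end{align*}
If a coefficient in the first line is non-zero, the corresponding coefficient in the second line is bounded away from zero, because $l_i$ is close to $d_i$. As $(B_\mu)_{ii}\ge0$, we get $|\la\Ric,\tilde D\ra|\le Cq_\mu(L)$.

Now put $K=L-\tilde D$. Then $\tr K=H-H_+$ and $|L|^2-2\la L,K\ra=n-|K|^2$. Substituting $\Ric=L'+HL-nI$ in $\la\Ric,K\ra$, we obtain
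\[
\Phi=2nH_++H|K|^2+2\la L',K\ra+2\la\Ric,\tilde D\ra\ge\Phi_+-|L'|^2/H-Cq_\mu(L).
\]
In view of (\ref{lyap:eq}), this proves (\ref{loj:eq}).

Consequently $\Phi_+-\Phi$ decays exponentially, and so does
\[ \int_t^{t+1}\big(|\mu'|+|L'|\big)\le C\big(\Phi_+-\Phi(t)\big)^{1/2}. \]
Thus $(\mu,L)$ converges exponentially to a stationary pair $(\nu,D)$. We may assume $D=\mathrm{diag}(d_i)$. Lemma \ref{ode:lem}, with small $\kappa$, gives exponentially decaying solutions of
\[ y_i'=(D-d_i)y_i+(L-D)(e_i+y_i). \]
The vectors $e^{td_i}(e_i+y_i)$ form a fundamental system for $Y'=LY$. Therefore
\[ Y(t)=\big(I+O(e^{-\delta t})\big)e^{tD}Y_\infty \]
for a constant isomorphism $Y_\infty$, which we use to identify $\g$ with $\R^n$. Then $g_t$ is exponentially close to $\hat g_t=\la e^{tD}\cdot,e^{tD}\cdot\ra$, and the bracket in the frame $e^{tD}$ converges to $\nu$. So $F_a=\mathrm{span}\{e_i:d_i\le a\}$ is a filtration with graded bracket $\nu$, and $\hat g_t$ is a model ray.
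\end{proof}

At the contracting end the limits are controlled by $G$ alone.

\begin{prop}
Let $G$ be non-abelian, and let $(\nu,D)$ be an accumulation point of a complete solution as $t\to-\infty$. Then $\nu\ne0$, and $|\Ric_\nu|/S(\nu)$ is the infimum of $|\Ric|/S$ over all left-invariant metrics on $G$.
\end{prop}

\begin{proof}
If $\nu=0$, then $H_-=n\ge H_+$. So the solution is stationary and $G$ is abelian, contrary to assumption. Along a geodesic, $S$ is a sum of exponentials with non-negative coefficients. Hence $f=\log S+2u/n$ is convex. It depends only on $\gamma$, and its gradient is $2\Ric^\circ/S$.

By (\ref{statid:eq}), along the solution $S\to S(\nu)=n|D^\circ|^2$ and $|\dot\gamma|\to v=|D^\circ|/H_-$ as $u\to-\infty$. For any $x\in\cP_1$ we have $f(x)-f(\gamma(u))\le|\grad f(x)|\dist(x,\gamma(u))$. Dividing by $|u|$ and passing to the limit gives $|\Ric^\circ|/S\ge1/(nv)$ at $x$. At $\nu$ equality holds, since $\Ric_\nu^\circ=H_-D^\circ$. Finally, $|\Ric|^2=|\Ric^\circ|^2+S^2/n$.
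\end{proof}

\subsection{Solutions with a prescribed structure at infinity}

Fix a structure at infinity with stationary pair $(\nu,D)$ and model ray $\hat g_t$, and put $H_0=\tr D$. Every curve in $\cP$ can be written as
\[ g_t=\la e^{J(t)}e^{tD}\cdot,e^{J(t)}e^{tD}\cdot\ra \]
with $J(t)$ symmetric. Then $|J|=\dist(g_t,\hat g_t)$. After normalizing the Haar measure, $u=H_0t+\tr J$.

\begin{prop}\label{local:prop}
Equation (\ref{E1}) has a solution on a half-line $\left[T,\infty\right[$ for which $(J,J')$ decays exponentially. For any two such solutions, the pairs $(J,J')$ differ by $O(e^{-at})$ for every $a<H_0$.
\end{prop}

\begin{proof}
Since $e^{tD}$ acts isometrically on $\cP$, equation (\ref{E1}) takes the form $J''=\Psi(J,J',\hat\mu(t))$, where $\Psi$ is smooth and $\Psi(0,0,\nu)=0$. Recall that $\hat\mu(t)\to\nu$ exponentially. By Lemma \ref{ode:lem}, it suffices to show that the linearization of $J''=\Psi(J,J',\nu)$ at $0$ has no exponent with real part in $\left]-H_0,0\right[$. The linearization is
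\[ J''+H_0J'+(\tr J')D=\cA J,\qquad \cA J=-R^{\cP}(J,D)D+\tfrac12(\Hess S)J, \]
where $R^{\cP}$ is the curvature tensor of $\cP$ and $\Hess S$ is the symmetric operator of the form $q_\nu$.

The operator $\cA$ is symmetric and non-negative. We have $\cA D=0$, because $q_\nu(D)=0$. We also have $\cA I=-2\Ric_\nu=2nI-2H_0D$, because $\Ric$ scales by $e^{-2s}$ along the geodesic with velocity $I$. So the equation splits along $\mathrm{span}\{I,D\}$ and its orthogonal complement.

On the complement $\tr J=0$, and for each exponent $\lambda$ the number $\lambda^2+H_0\lambda$ is an eigenvalue of $\cA$. For $J=\alpha I+\beta D$ we obtain
\[ \alpha''+H_0\alpha'=2n\alpha,\qquad \beta''+2H_0\beta'=-n\alpha'-2H_0\alpha , \]
where we put $\alpha=0$ if $D$ is a multiple of $I$. Here $\lambda^2+H_0\lambda=2n$ or $\lambda\in\{0,-2H_0\}$. In every case $\lambda$ is real, and $\lambda\ge0$ or $\lambda\le-H_0$.
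\end{proof}

\begin{prop}\label{uniq:prop}
Two complete solutions with the same structure at infinity coincide.
\end{prop}

\begin{proof}
By Proposition \ref{asym:prop}, $J$ decays exponentially for both solutions. Since $L$ is bounded, so are $J'$ and $J''=\Psi(J,J',\hat\mu)$. By interpolation $J'$ also decays exponentially. We apply Proposition \ref{local:prop} with $a=\frac34H_0$. It shows that the velocity vectors of the two curves at time $t$ have distance $O(e^{-3u/4})$ in the Sasaki metric of $T\cP$.

As $H\ge\sqrt{P_1}$, the times at which the two curves reach a given value of $u$ differ by $O(e^{-3u/4})$. Their velocities and accelerations are bounded, so the same estimate holds when we compare them at equal values of $u$. Let $\gamma_0,\gamma_1$ be the corresponding admissible curves, and use the notation of Proposition \ref{conv:prop}. We have shown that $d$ is $O(e^{-3u/4})$, and so is the difference of $p_1$ and the parallel transport of $p_0$. Hence $e^uw=O(e^{-u/2})$ as $u\to\infty$.

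As $u\to-\infty$ we also have $e^uw\to0$, because $p_0,p_1$ are bounded and $d$ grows at most linearly. Integrating (\ref{conv:eq}) over $\R$ shows that $d$ is constant, hence zero. By Proposition \ref{red:prop} the solutions differ by a translation in $t$. This translation is trivial, since $u=H_0t+o(1)$ for both.
\end{proof}

For existence we begin with a boundary value problem on a compact interval.

\begin{prop}\label{dir:prop}
For every admissible curve $\sigma:[u_-,u_+]\to\cP_1$ there is an admissible curve $\gamma$ on $[u_-,u_+]$ with the same end points and $\cE(\gamma)=0$.
\end{prop}

\begin{proof}
We modify $P$ where $S>S_1$. Choose a smooth non-decreasing function $\psi$ on $\left[0,\infty\right[$ with $\psi(s)=s/(n(n-1)-s)$ for $s\le S_1$, and put
\[ \varphi(s)=n(n-1)\exp\Big(-\int_0^s\frac{\psi(r)}r\,dr\Big). \]
Then $\varphi>0$ and $s\varphi'(s)=-\psi(s)\varphi(s)$, and $\varphi(S)=P$ for $S\le S_1$. Consider on $\R\times\cP_1$ the Lorentzian metric
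\[ e^{2u}\varphi(S)\big(-c^2du^2+g_{\cP_1}\big). \]
It is conformal to a product with complete Riemannian factor, so it is globally hyperbolic. By the Avez--Seifert theorem \cite{BEE}, two points of a globally hyperbolic spacetime which are joined by a timelike curve are joined by a timelike geodesic. We apply this to the end points of the graph of $\sigma$.

The geodesic is the graph of a curve $\gamma$ with $Q>0$, which is critical for $\int e^u\sqrt{\varphi(S)Q}\,du$. Parametrize it so that $H=du/dt=\sqrt{\varphi(S)/Q}$. Then $H^2-|L|^2=\varphi(S)$, and the computation (\ref{var:eq}) gives
\[ L'+HL=-\varphi'(S)\Ric+\theta I \]
for some function $\theta$. Differentiating $H^2-|L|^2=\varphi(S)$ yields $(n-1)\theta=\varphi-S\varphi'=(1+\psi)\varphi$. Therefore
\[
S''+HS'=q_\mu(L)-2\varphi'|\Ric|^2-2\theta S\ge\frac{2S\varphi}{n-1}\Big(\big((n-1)b-1\big)\psi(S)-1\Big).
\]
Since $\psi(S_*)=1/((n-1)b-1)$, the right-hand side is positive where $S>S_1$. So $S$ has no interior maximum larger than $S_1$. Hence $S\le S_1$ throughout, and $\cE(\gamma)=0$.
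\end{proof}

\begin{prop}\label{exist:prop}
Every structure at infinity is that of a complete solution.
\end{prop}

\begin{proof}
\emph{Step 1: an approximate solution.} We construct an admissible curve $\sigma:\R\to\cP_1$ with
\begin{equation}\label{sigma:eq}
v:=\sup|\dot\sigma|<c,\qquad\int_\R e^u|\cE(\sigma)|^2du<\infty .
\end{equation}
For large $u$, let $\sigma$ be given by a solution of (\ref{E1}) from Proposition \ref{local:prop}. Along it $H\to H_0$, $S\to S(\nu)<S_1$ and $Q\to(H_0^2-n)/H_0^2>0$. This solution need not satisfy (\ref{con:eq}), but $\chi$ is a constant multiple of $e^{-2u}$. Thus $H_\sigma=\vartheta H$ with $\vartheta=(1+\chi/P)^{-1/2}$, and
\[ \cE(\sigma)=\dot\vartheta L^\circ+(\vartheta-\vartheta^{-1})\Ric^\circ/H=O(e^{-2u}). \]
From a point with large $u$, continue the graph backwards along the geodesic of $\cP$ whose velocity is the matrix $A$ of Proposition \ref{pinch:prop}(i). On this half-geodesic $S<S_1$ and $Q$ is a positive constant, so $\cE$ is bounded. We round off the corner, which is possible because $S<S_1$ is an open condition and the ball $|\dot\sigma|<c$ is open and convex. The resulting curve satisfies (\ref{sigma:eq}).

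\emph{Step 2: a distance estimate.} Let $\gamma_R$ be the curve obtained from $\sigma|_{[-R,R]}$ by Proposition \ref{dir:prop}, and let $d=\dist(\sigma,\gamma_R)$. The constants below do not depend on $R$. Since $d(\pm R)=0$, integration of (\ref{conv:eq}) over $[-R,R]$ gives
\[ \sqrt{P_1}\int e^u\dot d^{\,2}\le\int e^ud\,|\cE(\sigma)| . \]
Moreover $\int e^ud^2=-2\int e^ud\,\dot d$, whence $\int e^ud^2\le4\int e^u\dot d^{\,2}$. By (\ref{sigma:eq}) and the Cauchy--Schwarz inequality, $\int e^u(d^2+\dot d^{\,2})\le C$. Integrating $\partial_u(e^ud^2)$, we conclude that
\begin{equation}\label{dist:eq}
\dist(\sigma(u),\gamma_R(u))\le Ce^{-u/2}.
\end{equation}

\emph{Step 3: a momentum estimate.} Write $p_R$, $H_R$ for the quantities $p$, $H_\gamma$ of $\gamma_R$, and put $K_R=e^{-R}|p_R(-R)|$. From $\cE(\gamma_R)=0$ and $S\le S_1$ we get $|\nabla_u(e^up_R)|\le Ce^u$. Hence
\begin{equation}\label{mom:eq}
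|p_R(u)|\le cH_R(u)\le K_Re^{-u}+C .
\end{equation}
We claim that $K_R\to0$. Suppose instead that $K_R\ge K>0$ along a sequence $R\to\infty$. Let $\beta_R$ be a Busemann function on $\cP_1$ whose gradient at $\gamma_R(-R)$ is $p_R/|p_R|$. It is convex and of class $C^2$, and its gradient has length one. So $\partial_u\la e^up_R,\grad\beta_R\ra\ge-Ce^u$. Together with (\ref{mom:eq}) this gives
\[ \partial_u(\beta_R\circ\gamma_R)\ge c\,\frac{K_R-Ce^u}{K_R+Ce^u}\qquad\text{whenever }Ce^u\le K . \]
Fix $v'$ with $v<v'<c$. There is a number $u_1$, independent of $R$, such that the right-hand side is at least $v'$ on $[-R,u_1]$. Since $\gamma_R(-R)=\sigma(-R)$, it follows from (\ref{dist:eq}) that
\[ v'(R+u_1)\le\dist(\gamma_R(-R),\gamma_R(u_1))\le v(R+u_1)+Ce^{-u_1/2}. \]
This is false for large $R$, which proves the claim.

\emph{Step 4: the limit.} By (\ref{dist:eq}) and (\ref{mom:eq}), a subsequence of the solutions $(\gamma_R,p_R)$ converges smoothly on compact sets. The limit is an admissible curve $\gamma$ on $\R$ with
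\[ \cE(\gamma)=0,\qquad\sqrt{P_1}\le H_\gamma\le C,\qquad\dist(\sigma,\gamma)\le Ce^{-u/2}. \]
By Proposition \ref{red:prop} it defines a solution of (\ref{E1}) and (\ref{E2}) for all $t\in\R$, with $(\mu,L)$ bounded.

To verify (\ref{E3}), let $X\in\g$ and put $N=Y(\ad X)Y^{-1}=\ad_\mu(YX)$. This is a trace-free derivation of $\mu$, and $N'=[L,N]$. Hence
\[ \big(e^u\tr(LN)\big)'=e^u\tr\big((\Ric+nI)N\big)=0 . \]
The constant $e^u\tr(LN)$ is bounded in absolute value by $Ce^u|YX|$. The logarithmic derivative of $e^u|YX|$ is at least $H-|L|\ge P_1/(2H)$, which is bounded below by a positive number. Letting $t\to-\infty$, we see that the constant is zero. So we have a complete solution.

By Proposition \ref{asym:prop} it has some structure at infinity, with grading derivation $D^*$ and model ray $\hat g^*$. Parametrize all curves by $u$. Then the mutual distances of $\hat g^*$, $\gamma$, $\sigma$ and $\hat g$ tend to zero as $u\to\infty$. In particular the geodesics $\hat g^*$ and $\hat g$ have the same speed, $\sqrt n/\tr D^*=\sqrt n/\tr D$. After a translation in $t$ we therefore have $\dist(g_t,\hat g_t)\to0$. By (\ref{rec:eq}), the solution has the prescribed structure at infinity.
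\end{proof}

\subsection{Classification of complete solutions}

The group $\mathrm{Aut}(\g)\times\R$ acts on structures at infinity, where $\tau\in\R$ multiplies $\|\cdot\|_a$ by $e^{a\tau}$. Under (\ref{rec:eq}) this corresponds to the action of automorphisms of $G$ and of translations in $t$.

\begin{thm}\label{main:thm}
Let $G$ be a simply connected unimodular solvable Lie group of dimension $n\ge2$ with positive semi-definite Killing form.
\begin{enumerate}[(i)]
\item A complete connected Einstein manifold of dimension $n+1$ with a proper isometric $G$-action is either flat, in which case $G$ is abelian, or equivariantly homothetic to a complete solution on $\R\times G$.
\item Formula (\ref{rec:eq}) defines a bijection from the set of complete solutions on $\R\times G$ onto the set of structures at infinity on $\g$.
\item Let $G$ be nilpotent. Then a complete solution is homogeneous if and only if it is stationary. Two complete solutions are isometric if and only if their structures at infinity lie in the same orbit of $\mathrm{Aut}(\g)\times\R$.
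\end{enumerate}
\end{thm}

\begin{proof}
Part (i) follows from Proposition \ref{bounds:prop} and the discussion of (\ref{metric:eq}). Part (ii) combines Propositions \ref{asym:prop}, \ref{uniq:prop} and \ref{exist:prop}.

For (iii) we use two known facts about left-invariant metrics on simply connected groups. Isometric completely solvable groups are isometrically isomorphic \cite{A,GW}. An isometry between nilpotent groups is an isomorphism followed by a left translation \cite{W}.

For nilpotent $\nu$ the Einstein solvmanifold $\R\ltimes_DG_\nu$ is completely solvable. On its Lie algebra, the linear form $\tr\circ\ad$ has norm $\tr D$ and kernel $(\R^n,\nu)$. By the first fact, its isometry class determines $(\nu,D)$ up to $\mathrm O(n)$. In particular, isometric stationary solutions differ by an automorphism of $G$.

Now let $g$ be non-stationary. In exponential coordinates on $G$, the metric based at $(t,e)$ depends smoothly on $(\mu(t),L(t))$. So by Proposition \ref{asym:prop} it has as pointed limits two Einstein solvmanifolds with $\tr D=H_-$ and $\tr D=H_+>H_-$. These are not isometric, and hence $g$ is not homogeneous. It follows that the orbits of the identity component of its isometry group are the $G$-orbits. An isometry onto another complete solution therefore preserves the orbits and the normal geodesics. Since $H>0$ for both solutions, it has the form $(t,x)\mapsto(t+\tau,\phi(x))$. By the second fact, $\phi$ is an automorphism up to a left translation. The converse statements are clear.
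\end{proof}

\begin{cor}\label{PE:cor}
Let $G$ be as in Theorem \ref{main:thm}. For every left-invariant metric $h$ on $G$ there is exactly one complete Einstein metric (\ref{metric:eq}) with constant $-n$ such that $e^{-2t}g_t\to h$ as $t\to\infty$. It is invariant under all automorphisms of $G$ which preserve $h$. In particular, every closed infranilmanifold $\Sigma$ of dimension at least two, with a metric induced from a left-invariant one, is the conformal infinity of a complete Einstein metric on $\R\times\Sigma$ whose other end has finite volume.
\end{cor}

\begin{proof}
Apply Theorem \ref{main:thm}(ii) to the trivial filtration. The invariance follows from uniqueness. The volume of the end $t\le0$ is finite because $u'\ge\sqrt{P_1}$.
\end{proof}

\begin{cor}\label{heis:cor}
Up to homothety, the complete Einstein manifolds of dimension $2m+2$ with a proper isometric action of $\mathrm{Heis}_{2m+1}$ are in bijection with the data
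\[ k\in\{0,\dots,m\},\qquad 1=\lambda_{k+1}\ge\lambda_{k+2}\ge\dots\ge\lambda_m>0 . \]
For $k=m$ the list is empty and the metric is complex hyperbolic. All the other metrics are inhomogeneous. In particular, for $m=1$ the only two are the complex hyperbolic metric and the complete one-loop deformed universal hypermultiplet.
\end{cor}

\begin{proof}
We determine the structures at infinity, with $n=2m+1$. The algebra $\gr\g$ is a limit of algebras isomorphic to $\g$, so it is nilpotent and its derived algebra has dimension at most one. Hence, in a suitable orthonormal basis, its non-zero brackets are $[X_i,Y_i]=\lambda_iZ$ with $\lambda_i>0$, for $1\le i\le k$ and some $k\le m$.

If $k=0$, then $D=I$, and the structure at infinity is a scalar product on $\g$. It has an orthonormal basis with $[X_i,Y_i]=\lambda_iZ$ for $1\le i\le m$, and the unordered list of the $\lambda_i>0$ classifies it under $\mathrm{Aut}(\g)$.

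Let $k\ge1$. The Ricci endomorphism of $\gr\g$ is $-\frac12\lambda_i^2$ on $X_i,Y_i$, is $\frac12\sum\lambda_j^2$ on $Z$, and vanishes on the remaining basis vectors. So $\Ric+nI$ is a derivation if and only if $\lambda_i^2=2n/(k+2)$ for all $i\le k$. The eigenvalues $a_1<a_2<a_3$ of $D$ are then in the ratio
\[ (k+1):(k+2):(2k+2), \]
with multiplicities $2k$, $2(m-k)$ and $1$. It follows that $F_{a_2}$ is a complement to the center of $\g$, hence a symplectic vector space, and that $F_{a_1}$ is a symplectic subspace of it. Identify $F_{a_2}/F_{a_1}$ with the symplectic complement of $F_{a_1}$, and $\g/F_{a_2}$ with the center. We obtain an adapted orthonormal basis of $\g$ with $[X_i,Y_i]=\lambda_iZ$ for $1\le i\le m$. Since $2a_2>a_3$, the brackets with $i>k$ vanish in $\gr\g$. Thus $\lambda_{k+1},\dots,\lambda_m$ are arbitrary positive numbers, and their unordered list classifies the structure under $\mathrm{Aut}(\g)$.

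A translation $\tau$ multiplies the list by $e^{-\tau}$ if $k=0$, and by $e^{(a_3-2a_2)\tau}$ otherwise. Theorem \ref{main:thm} now gives the classification. A solution can be stationary only if $\gr\g\cong\g$, that is, only if $k=m$. Complex hyperbolic space in horospherical coordinates is stationary, so it is the solution with $k=m$. For $m=1$ the complete one-loop deformed universal hypermultiplet is a non-stationary complete solution \cite{CS}, so it is the solution with $k=0$.
\end{proof}

\begin{rem}
The Einstein metric on $\R\times\mathrm{Heis}_{2m+1}$ found in \cite{T} is the one with $k=0$ and $\lambda_1=\dots=\lambda_m=1$. For $0<k<m$ the expanding end is modelled on the Einstein extension of $\mathrm{Heis}_{2k+1}\times\R^{2(m-k)}$, which is neither real nor complex hyperbolic.
\end{rem}

\begin{rem}
Unimodularity cannot be dropped from Theorem \ref{main:thm}. Hyperbolic $n$-space is a completely solvable group with a left-invariant metric $h$, and $dt^2+\cosh^2(t)\,h$ is a complete Einstein metric with two expanding ends. We make no claim about unimodular groups whose Killing form takes negative values, where (\ref{q:eq}) can fail. Nor do we treat singular orbits, which can occur only if the group is not simply connected.
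\end{rem}

\begin{thebibliography}{BEE}

\bibitem[A]{A} D.\,V.\ Alekseevskii, \emph{Conjugacy of polar factorizations of Lie groups}, Math.\ USSR Sb.\ \textbf{13} (1971), 12--24.

\bibitem[BEE]{BEE} J.\,K.\ Beem, P.\,E.\ Ehrlich and K.\,L.\ Easley, \emph{Global Lorentzian geometry}, 2nd ed., Marcel Dekker, 1996.

\bibitem[Bi]{Bi} O.\ Biquard, \emph{M\'etriques d'Einstein asymptotiquement sym\'etriques}, Ast\'erisque \textbf{265} (2000).

\bibitem[BM]{BM} O.\ Biquard and R.\ Mazzeo, \emph{Parabolic geometries as conformal infinities of Einstein metrics}, Arch.\ Math.\ (Brno) \textbf{42} (2006), suppl., 85--104.

\bibitem[BL]{BL} C.\ B\"ohm and R.\,A.\ Lafuente, \emph{Non-compact Einstein manifolds with symmetry}, J.\ Amer.\ Math.\ Soc.\ \textbf{36} (2023), 591--651.

\bibitem[CM]{CM} V.\ Cort\'es and \'A.\ Murcia, \emph{Heisenberg-invariant self-dual Einstein manifolds}, arXiv:2111.11361.

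\bibitem[CS]{CS} V.\ Cort\'es and A.\ Saha, \emph{Four-dimensional Einstein manifolds with Heisenberg symmetry}, arXiv:2104.07280.

\bibitem[D]{D} B.\,S.\ DeWitt, \emph{Quantum theory of gravity. I. The canonical theory}, Phys.\ Rev.\ \textbf{160} (1967), 1113--1148.

\bibitem[EW]{EW} J.-H.\ Eschenburg and M.\,Y.\ Wang, \emph{The initial value problem for cohomogeneity one Einstein metrics}, J.\ Geom.\ Anal.\ \textbf{10} (2000), 109--137.

\bibitem[GW]{GW} C.\,S.\ Gordon and E.\,N.\ Wilson, \emph{Isometry groups of Riemannian solvmanifolds}, Trans.\ Amer.\ Math.\ Soc.\ \textbf{307} (1988), 245--269.

\bibitem[Ha]{Ha} P.\ Hartman, \emph{On homotopic harmonic maps}, Canad.\ J.\ Math.\ \textbf{19} (1967), 673--687.

\bibitem[He]{He} J.\ Heber, \emph{Noncompact homogeneous Einstein spaces}, Invent.\ Math.\ \textbf{133} (1998), 279--352.

\bibitem[La]{La} J.\ Lauret, \emph{Ricci soliton solvmanifolds}, J.\ Reine Angew.\ Math.\ \textbf{650} (2011), 1--21.

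\bibitem[LL]{LL} M.\ Li and H.\ Liu, \emph{Poincar\'e--Einstein 4-manifolds with cusps}, arXiv:2605.25462.

\bibitem[T]{T} A.\ Thompson, \emph{Inhomogeneous deformations of Einstein solvmanifolds}, arXiv:2305.05923.

\bibitem[W]{W} E.\,N.\ Wilson, \emph{Isometry groups on homogeneous nilmanifolds}, Geom.\ Dedicata \textbf{12} (1982), 337--346.

\end{thebibliography}

\end{document}
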